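\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\e}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\lip}[1]{[\![#1]\!]}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title{\textbf{Cantor families of periodic oscillations\\ of a three-dimensional liquid drop}}
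\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a three-dimensional drop of ideal liquid, held together by surface tension, has smooth time-periodic axisymmetric oscillations of small amplitude. They bifurcate from the lowest Rayleigh frequency and from infinitely many higher ones, and they exist for a set of amplitudes of density one at zero. The problem has no physical parameter, and we verify the nondegeneracy of the bifurcation equation and a twist condition by $p$-adic arguments. The quasilinear equations are then solved by a Nash-Moser scheme with first order Melnikov conditions.
\end{abstract}
\tableofcontents

\section{Introduction}
In this paper we construct time-periodic standing oscillations of a drop of incompressible, inviscid, irrotational liquid in the absence of gravity. The drop occupies a domain $\Omega_t\subset\R^3$ with boundary $\Sigma_t$, and its velocity potential $\Phi$ satisfies
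\begin{equation}\label{drop}
\begin{cases}
\Delta_{\R^3}\Phi=0&\text{in }\Omega_t,\\
\text{normal velocity of }\Sigma_t=\partial_{\mathbf n}\Phi&\text{on }\Sigma_t,\\
\partial_t\Phi+\frac12|\nabla_{\R^3}\Phi|^2+H=2&\text{on }\Sigma_t.
\end{cases}
\end{equation}
Here $H$ is the sum of the principal curvatures, and density and surface tension are equal to $1$. The unit ball at rest is an equilibrium. Rayleigh \cite{Ray} found in 1879 that, in the linear approximation, a deformation proportional to the Legendre polynomial $P_n=P_n(\cos\theta)$ oscillates with frequency
\[
\omega_n=\sqrt{n(n-1)(n+2)},\qquad n\ge2 .
\]

Oscillations of finite amplitude have been studied numerically and in experiments, see for instance \cite{LM,BHK}. Tsamopoulos and Brown \cite{TB} computed the first terms of their Lindstedt series. Natarajan and Brown \cite{NB} analyzed formally the cubic resonances, which include the relation $\omega_4=3\omega_2$. Such expansions do not show that periodic motions exist, because the divisors $l\omega_n-\omega_k$ may be zero or arbitrarily small and the equations lose derivatives.

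On the rigorous side, the Cauchy problem is locally well posed \cite{BG,CS}. The existence of periodic oscillations was posed as an open problem by Shao \cite{Shao}, who observed that the resonances are the integer points of an elliptic curve. Baldi, Julin and La Manna \cite{BJL} then constructed \emph{rotating} waves, namely drops of fixed shape whose profile turns at constant speed; see also \cite{BLL1}, and \cite{LS,BLL2} for drops with constant vorticity. Rotating waves are stationary in a moving frame and involve no small divisors. To our knowledge, no periodic solution of \eqref{drop} whose shape changes in time was known.

We prove that such solutions exist. We follow the strategy used by Silimbani \cite{Sil} for the resonant cubic Klein-Gordon equation on $\mathbb S^3$, which develops that of Berti and Bolle \cite{BB}. One finds a nondegenerate solution of the bifurcation equation from the product rule of the symmetric eigenfunctions. One then compares the sphere with a circle to obtain the asymptotics of the perturbed frequencies, and runs a Nash-Moser scheme in which the amplitude is the only parameter. For the drop, the nonresonance conditions take the form
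\begin{equation}\label{melintro}
\Big|\frac{\omega}{\mu}\,l\pm\big(k+\tfrac12\big)^{3/2}+O(k^{1/2})\Big|\gtrsim\frac{\e^3}{k^2},
\end{equation}
where $\e$ is the amplitude, $\omega$ is the frequency, and $\mu$ is determined by the length of the meridians of the drop. Since the problem is quasilinear, $\mu$ changes with $\e$ as fast as $\omega$ does, and we have to show that the two effects do not cancel.

\subsection{Main Result}
\begin{definition}[Zonal functions]
A function on $\Sp$ is \emph{zonal} if it is invariant under the rotations about the vertical axis and under the reflection in the equator. The smooth zonal functions are the smooth, even, $\pi$-periodic functions of the colatitude $\theta$.
\end{definition}
We write $\langle f\rangle$ for the mean over $\Sp$, $[f]:=\frac1\pi\int_0^\pi f\,d\theta$ for the mean over a meridian, and $\overline f$ for the mean over $t\in\T:=\R/2\pi\Z$. The operators $\nabla,\dv,\Delta$ are those of $\Sp$. The functions $e_k:=\sqrt{2k+1}\,P_k$, with $k\ge0$ even, form an orthonormal basis of the zonal functions. We set
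\[
Ke_k:=K_ke_k,\qquad K_k:=k+\tfrac12,\qquad d_k:=(k-1)(k+2),
\]
so that $\Delta=\frac14-K^2$ and $\omega_k^2=kd_k$.

\begin{definition}
For $f=\sum f_{l,k}e^{ilt}e_k$, $s\in\N=\{0,1,\dots\}$ and $r\in\R$, let
\[
\|f\|_{s,r}^2:=\sum_{l,k}(|l|+K_k)^{2s}K_k^{2r}|f_{l,k}|^2,\qquad\|f\|_s:=\|f\|_{s,0}.
\]
We denote by $\cX$ the space of pairs $u=(\zeta,\chi)$ of real smooth zonal functions on $\T\times\Sp$, with $\zeta$ even and $\chi$ odd in $t$. Its scalar product is $(u,u'):=\overline{\langle\zeta\zeta'+\chi\chi'\rangle}$.
\end{definition}

\begin{definition}\label{adm}
An even integer $n\ge2$ is \emph{nonresonant} if $\omega_k/\omega_n\notin\N$ for all even $k>n$. It is \emph{admissible} if, in addition, it is not of the form $2^a+2^b$ with $a>b$ and $\min\{b,a-b\}\le2$.
\end{definition}

\begin{theorem}\label{main}
There are infinitely many admissible integers, and there is $n_*$ with the following property. Let $n=2$, or let $n\ge n_*$ be admissible, and let $s\in\N$. Then there exist $\e_0,C>0$ and a relatively closed set $\mathcal C\subset(0,\e_0]$, with
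\begin{equation}\label{density}
|(0,\eta]\setminus\mathcal C|\le C\eta^2\qquad\text{for all }\eta\le\e_0,
\end{equation}
such that for every $\e\in\mathcal C$ the system \eqref{drop} has a $C^\infty$ solution of minimal period $2\pi/\omega(\e)$, where $|\omega(\e)-\omega_n|\le C\e^2$. Its surface is the radial graph of $R_\e(\omega(\e)t,\theta)$, where $R_\e$ is zonal, even and $2\pi$-periodic in time, and
\[
\|R_\e-1-\e h_n\|_s\le C\e^2,\qquad
h_n:=\begin{cases}P_2\cos t+\varrho\,P_4\cos3t&\text{if }n=2,\\ P_n\cos t&\text{if }n>2.\end{cases}
\]
Here $\varrho$ is any real root of the cubic \eqref{cubic}, which is irreducible over $\mathbb Q$.
\end{theorem}

Some comments are in order.
\begin{enumerate}
\item The solutions are standing waves: the whole liquid is at rest twice in each period. Their volume is $\frac{4\pi}3+O(\e^2)$, and it can be given any value by the scaling $\Omega_t\mapsto a\,\Omega_{a^{-3/2}t}$, which only changes the constant in the last equation of \eqref{drop}. Different $n$ give different families, since the minimal periods at fixed volume have different limits.
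\item The case $n=2$ is the prolate-oblate oscillation. Since $\varrho\ne0$, the resonance $\omega_4=3\omega_2$ brings in the fourth harmonic already at first order in $\e$.
\item We do not compute $n_*$, we do not treat odd $n$, and we make no claim about stability.
\end{enumerate}

For a two-dimensional fluid with a nearly flat surface, much more is known. Standing gravity waves were constructed by Plotnikov and Toland \cite{PT} and by Iooss, Plotnikov and Toland \cite{IPT}. Standing gravity-capillary waves are due to Alazard and Baldi \cite{AB}, and quasi-periodic ones to Berti and Montalto \cite{BM}. The closest of these works to ours is \cite{AB}, where the dispersion also has order $\frac32$. There the resonances are avoided by choosing the surface tension in a set of full measure. For the drop this is not possible, because all physical constants can be scaled out. The combination of a Lyapunov-Schmidt decomposition with a Newton scheme goes back to Craig and Wayne \cite{CW}.

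\subsection{Ideas of the proof}\label{ideas}
We use the Hamiltonian form of \eqref{drop}, see \cite{BG,BJL}. Write $\Sigma_t$ as the radial graph of $R=(1+3\zeta)^{1/3}$. Its area element is $\mathfrak m=R\sqrt{R^2+|\nabla R|^2}$. If $\psi$ is the boundary value of the harmonic function $\Phi$, let $G\psi=G(\zeta)\psi:=\mathfrak m\,\partial_{\mathbf n}\Phi$. The operator $G$ is symmetric, and $G_0:=G(0)$ satisfies $G_0P_k=kP_k$.

We rescale time so that the period is $2\pi$, and put $\psi=\omega\chi$, $\lambda=\omega^2$. Then \eqref{drop} becomes
\begin{equation}\label{eqF}
\cF(\lambda,u):=\big(-\lambda(\chi_t+\mathcal T')-H+2,\ \lambda(\zeta_t-G\chi)\big)=0,\qquad u=(\zeta,\chi)\in\cX,
\end{equation}
where
\[
\mathcal T'=\mathcal T'(\zeta,\chi):=\frac{|\nabla\chi|^2}{2R^2}-\frac{(G\chi+\nabla R\cdot\nabla\chi)^2}{2\mathfrak m^2}.
\]
The map $\cF(\lambda,\cdot)$ takes values in $\cX$. It is the gradient of the action
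\begin{equation}\label{action}
\overline{\lambda\langle\chi\zeta_t\rangle-\lambda\mathcal T-\mathcal U},\qquad\mathcal T:=\tfrac12\langle\chi\,G\chi\rangle,\qquad\mathcal U:=\langle\mathfrak m-2\zeta\rangle .
\end{equation}
The number $\mu$ in \eqref{melintro} is
\begin{equation}\label{mu}
\mu(u):=\overline{\ell^{-3/2}},\qquad\ell(t):=\Big[\sqrt{R^2+R_\theta^2}\Big],
\end{equation}
so that $\pi\ell(t)$ is the length of a meridian. The proof rests on three points.
\begin{itemize}
\item \emph{Nondegeneracy and twist} (Section \ref{secbif}). The bifurcation equation has rational coefficients. For $n=2$ it reduces to a cubic, which we show to be irreducible by looking at the prime $17$. The twist and the detuning of any further resonance are nonzero rational polynomials of degree at most two in its root, so they cannot vanish. For large $n$, the second order coefficients of $\mu$ and of $\omega/\omega_n$ have different $2$-adic valuations.
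\item \emph{Reduction of the linearized operator} (Sections \ref{seccalc} and \ref{secred}). The map $e_k\mapsto e^{iky}$ turns the operators of the problem into Toeplitz pseudodifferential operators on a circle, in which the poles play no special role. We can then adapt the reductions of \cite{AB,BM}, using only commutator expansions as in \cite{BGMR}.
\item \emph{Inversion} (Section \ref{secinv}). The bifurcation analysis gives an approximate inverse whose error is small but unbounded. The reduction gives one whose error is large but smoothing. We combine them so that the errors multiply.
\end{itemize}
The Nash-Moser iteration and the measure estimate are in Section \ref{secnm}.

\section{Solution of the Bifurcation Equation}\label{secbif}
Let $\beta_j:=4^{-j}\binom{2j}{j}$. The product rule of the Legendre polynomials \cite{Ad} reads
\begin{equation}\label{product}
P_aP_b=\sum_kc_{ab}^kP_k,\qquad c_{ab}^k=\frac{2k+1}{2g+1}\,\frac{\beta_{g-a}\beta_{g-b}\beta_{g-k}}{\beta_g},\qquad2g=a+b+k,
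\end{equation}
where $k=|a-b|,|a-b|+2,\dots,a+b$. Applying $\Delta$, we see that the coefficient of $P_k$ in $\nabla P_a\cdot\nabla P_b$ is $\frac12\big(a(a+1)+b(b+1)-k(k+1)\big)c_{ab}^k$.

Fix an even $n\ge2$, and let $\lambda_0:=\omega_n^2$ and $\cL_0:=D_u\cF(\lambda_0,0)$. On the pairs $(f\cos lt,\,g\sin lt)P_k$, with $f,g\in\R$, the operator $\cL_0$ acts as
\[
-\begin{pmatrix}d_k&\lambda_0l\\ \lambda_0l&\lambda_0k\end{pmatrix}\quad\text{if }l\ge1,\qquad-d_k\ne0\quad\text{if }l=0 .
\]
Its kernel $V\subset\cX$ is therefore spanned by
\[
\varphi_l:=\Big(\cos lt,\,-\frac lk\sin lt\Big)P_k,\qquad\text{where }kd_k=\lambda_0l^2,\quad l\ge1,\quad k\text{ even}.
\]
We call these values of $l$ \emph{resonant}. Let $\Pi$ be the orthogonal projector on $V$, and let $\cL_0^{-1}$ be the inverse of $\cL_0$ on $V^\perp$, extended by $0$ on $V$. The determinants of the blocks are integers, so $\|\cL_0^{-1}f\|_s\lesssim\|f\|_{s+2}$. On an invertible block, the bilinear form $(\cdot,\cL_0^{-1}\cdot)$ is
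\begin{equation}\label{form}
-\frac{kff'-l(fg'+gf')+d_kgg'/\lambda_0}{2(2k+1)(kd_k-\lambda_0l^2)}\quad\text{if }l\ge1,\qquad-\frac{ff'}{(2k+1)d_k}\quad\text{if }l=0 .
\end{equation}

\begin{lemma}[Resonances]\label{res}
The space $V$ is finite dimensional. If $n=2$, the resonant $l$ are $1$ (with $k=2$), $3$ (with $k=4$), and possibly some larger odd integers, which differ from each other and from $3$ by more than $6$. There are infinitely many admissible integers.
\end{lemma}
\begin{proof}
By Siegel's theorem \cite{Sie}, an equation $\lambda_0l^2=p(k)$, where $p$ is an integer cubic with distinct roots, has finitely many integer solutions. This proves the first claim.

For $n=2$ and $k=2m$ the equation is $m(2m-1)(m+1)=2l^2$. The factor $m$ is prime to the other two, and $\gcd(2m-1,m+1)$ is $1$ or $3$. If it is $1$, then $2m-1=a^2$, and $(m,m+1)$ is $(2b^2,c^2)$ or $(b^2,2c^2)$. The first option is impossible modulo $4$. The second gives $4c^2-a^2=3$, so $m=l=1$. If the gcd is $3$, then $m\equiv2\pmod3$ is not a square. Hence
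\[
2m-1=3a^2,\qquad m=2b^2,\qquad m+1=3c^2,\qquad l=3abc .
\]
Here $a$ and $c$ are odd, and so is $b$, because $4b^2=3a^2+1\equiv4\pmod8$. The smallest solution is $a=b=c=1$, and each of $a,b,c$ increases by at least $2$ from one solution to the next. The second claim follows.

Finally, let $n_0$ be any positive multiple of $62$, and let $n\ge n_0$ be the largest even integer with $\omega_n/\omega_{n_0}\in\N$. Then $n$ is nonresonant. Moreover $31$ divides $\omega_n^2$, so $n\equiv0,1$ or $-2\pmod{31}$. The powers of $2$ modulo $31$ are $1,2,4,8,16$, and the only sum of two of them in these classes is $16+16$. Thus $n=2^a+2^b$ forces $a\equiv b\equiv4\pmod5$, and $n$ is admissible.
\end{proof}

From now on $n=2$ or $n$ is admissible, so all resonant $l$ are odd. The part of $G(\zeta)\chi$ linear in $\zeta$ is $-G_0(\zeta G_0\chi)-\dv(\zeta\nabla\chi)$, see \eqref{shape} below. Expanding $\mathcal T'$ and $\mathfrak m$, we find the cubic and quartic parts of $\overline{\lambda_0\mathcal T+\mathcal U}$:
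\begin{align}
\cH_3&=\overline{\big\langle\tfrac43\zeta^3-2\zeta|\nabla\zeta|^2+\tfrac{\lambda_0}2\zeta\big(|\nabla\chi|^2-(G_0\chi)^2\big)\big\rangle},\nonumber\\
\cH_4&=\overline{\big\langle-\tfrac73\zeta^4+7\zeta^2|\nabla\zeta|^2-\tfrac18|\nabla\zeta|^4\big\rangle}\label{H4}\\
&\quad+\tfrac{\lambda_0}2\,\overline{\big\langle(\zeta G_0\chi)\,G_0(\zeta G_0\chi)+\zeta^2\big(G_0\chi\,\Delta\chi+2(G_0\chi)^2-|\nabla\chi|^2\big)\big\rangle}.\nonumber
\end{align}
The gradient of $\cH_3$ is
\begin{equation}\label{H3}
\cH_3'=\Big(4\zeta^2+2|\nabla\zeta|^2+4\zeta\Delta\zeta+\tfrac{\lambda_0}2\big(|\nabla\chi|^2-(G_0\chi)^2\big),\ -\lambda_0\big(G_0(\zeta G_0\chi)+\dv(\zeta\nabla\chi)\big)\Big).
\end{equation}
Since the resonant $l$ are odd, $\cH_3$ vanishes on $V$. For $u=\sum x_l\varphi_l\in V$ we define
\begin{equation}\label{IQ}
I(u):=\sum_l\frac{l^2x_l^2}{4k(2k+1)},\qquad\cQ(u):=\cH_4(u)+\tfrac12\big(\cH_3'(u),\cL_0^{-1}\cH_3'(u)\big),
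\end{equation}
where $k$ is the degree of $\varphi_l$. The form $I$ is the restriction to $V$ of the $\lambda$-derivative of the quadratic part of \eqref{action}.

We prescribe the amplitude of $\varphi_1$ and use the coordinate that becomes free to carry the frequency. Write each $w\in\cX$ as $w=w^0\varphi_1+w'$ with $w^0\in\R$ and $w'\perp\varphi_1$, and set
\begin{equation}\label{defF}
F(\e,w):=\cF(\lambda_0+\e w^0,\ \e\varphi_1+w').
\end{equation}
Let $\Pi w=\e z$, with $z=\nu\varphi_1+z'\in V$. The range equation $(1-\Pi)F=0$ determines $(1-\Pi)w$ as a formal power series in $\e$, whose coefficients are polynomials in $z$ with values in $\cX$. The corresponding $\lambda$ and $u$ are
\begin{equation}\label{u12}
\lambda=\lambda_0+\nu\e^2,\qquad u=\e u_1+\e^2u_2+\dots,\qquad u_1=\varphi_1+z',\qquad u_2=\cL_0^{-1}\cH_3'(u_1).
\end{equation}
Substituting, we get $\Pi F=\e^3(\fB(z)+O(\e))$, where $\fB(z)$ is the gradient on $V$ of $\nu I-\cQ$ at $u_1$. The \emph{bifurcation equation} is $\fB(z)=0$. Since $R=1+\zeta-\zeta^2+\dots$, we also have $\mu(u)=1+\mu_2\e^2+\dots$, with
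\begin{equation}\label{mu2}
\mu_2=-\tfrac32\,\overline{\big[\zeta_2-\zeta_1^2+\tfrac12|\nabla\zeta_1|^2\big]}+\tfrac{15}8\,\overline{[\zeta_1]^2}.
\end{equation}

\begin{proposition}\label{bif}
Let $n=2$, or let $n$ be admissible and large. There is $z\in V$ such that $\fB(z)=0$, the differential $D\fB(z)$ is invertible, $\zeta_1=h_n$, and the twist
\begin{equation}\label{twist}
\tau:=\frac{\nu}{2\lambda_0}-\mu_2
\end{equation}
is not zero.
\end{proposition}
We denote by $\ord_p$ the $p$-adic valuation on $\mathbb Q$.

\begin{proof}[Proof for $n=2$]
Here $\lambda_0=8$. The quartic form $\cQ$ has rational coefficients, and it contains a monomial $x_{l_1}x_{l_2}x_{l_3}x_{l_4}$ only if $l_1\pm l_2\pm l_3\pm l_4=0$ for some signs. On the span of $\varphi_1,\varphi_3$ we thus have
\[
I=\frac{x_1^2}{40}+\frac{x_3^2}{16},\qquad\cQ=q_0x_1^4+q_1x_1^3x_3+q_2x_1^2x_3^2+q_4x_3^4 .
\]
Every term of $\cQ$ is a pairing of two quadratic expressions, which we expand in Legendre polynomials and time harmonics.

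\emph{Step 1: $q_1=3/308$.} We have
\[
\zeta=x_1P_2\cos t+x_3P_4\cos3t,\qquad\chi=-\tfrac12x_1P_2\sin t-\tfrac34x_3P_4\sin3t,
\]
\[
P_2^2=\tfrac15+\tfrac27P_2+\tfrac{18}{35}P_4,\qquad P_2P_4=\tfrac27P_2+\tfrac{20}{77}P_4+\tfrac5{11}P_6 .
\]
The terms in $x_1^2$ and in $x_1x_3$ have in common only the time frequency $2$ and the degrees $k=2,4$. Put $\gamma=6-\frac12k(k+1)$ and $\gamma'=\gamma+7$. The table lists the coefficients of $P_k\cos2t$ (of $P_k\sin2t$ in the last two columns), divided by $c_{22}^kx_1^2$ in the first row and by $c_{24}^kx_1x_3$ in the second.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{cccccccc}
\zeta^2&|\nabla\zeta|^2&\zeta\Delta\zeta&|\nabla\chi|^2&(G_0\chi)^2&G_0\chi\,\Delta\chi&\zeta G_0\chi&\dv(\zeta\nabla\chi)\\ \hline
\frac12&\frac\gamma2&-3&-\frac\gamma8&-\frac12&\frac32&-\frac12&\frac{6-\gamma}4\\
1&\gamma'&-13&\frac{3\gamma'}8&3&-12&-1&6-\frac{\gamma'}8
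\end{array}
\]
By \eqref{H3}, the corresponding components of $\cH_3'$ are
\[
(f,g)=\big(\tfrac\gamma2-8,\ 4k+2\gamma-12\big),\qquad(f',g')=\big(\tfrac72\gamma'-60,\ 8k+\gamma'-48\big).
\]
Apart from the weight $c_{22}^kc_{24}^k/(2k+1)$, the contribution of \eqref{H4} to $q_1$ is
\[
A_k=-\tfrac76+\tfrac74(\gamma+\gamma')-\tfrac1{16}\gamma\gamma'+2k-5+\tfrac14\gamma-\tfrac38\gamma',
\]
and by \eqref{form} that of the second term of $\cQ$ is
\[
B_k=-\frac{kff'-2(fg'+gf')+d_kgg'/8}{2(kd_k-32)} .
\]
The values are as follows.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|cccccc}
k&(\gamma,\gamma')&(f,g)&(f',g')&A_k&B_k&\text{weight}\\ \hline
2&(3,10)&(-\frac{13}2,2)&(-25,-22)&\frac{377}{24}&\frac{39}{16}&\frac4{245}\\
4&(-4,3)&(-10,-4)&(-\frac{99}2,-13)&-\frac{31}{24}&-\frac{1441}{80}&\frac8{539}
\end{array}
\]
Therefore $q_1=\frac4{245}\cdot\frac{871}{48}-\frac8{539}\cdot\frac{4633}{240}=\frac3{308}$.

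\emph{Step 2: $\ord_{17}q_0\ge0$, $\ord_{17}q_2\ge0$ and $\ord_{17}q_4=-2$.} The numbers $\beta_0,\dots,\beta_8$ are $17$-adic units. By \eqref{product}, all $c_{ab}^k$ with $a,b\in\{2,4\}$ are $17$-adic integers, and $c_{44}^8=\beta_4^2/\beta_8$ is a unit. So $17$ can enter a denominator only through $2k+1$, $d_k$ or $kd_k-8l^2$.

The first is divisible by $17$ only for $k=8$, and this degree occurs only in the terms in $x_3^2$. For $k=0,2,4,6,8$ we have $d_k=-2,4,18,40,70$ and $kd_k/8=0,1,9,30,70$. With $l\in\{2,4,6\}$, the only further multiple of $17$ is $kd_k-8l^2=16\cdot17$, at $(l,k)=(6,8)$. The component of $\cH_3'$ in this block, divided by $c_{44}^8x_3^2$, is
\[
f=2-16-40+4\big(\tfrac92+\tfrac92\big)=-18,\qquad g=-8\big(-12+\tfrac{27}2\big)=-12 .
\]
The numerator in \eqref{form} is $8f^2-12fg+\frac{70}8g^2=1260$, which is prime to $17$. Hence this term of $q_4$ has valuation $-2$, and all its other terms have valuation at least $-1$.

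\emph{Step 3: solution and nondegeneracy.} Take $u_1=\varphi_1+\varrho\varphi_3$. The components of $\fB$ along the other $\varphi_l$ vanish, because those $l$ exceed $9$. The two remaining equations are
\begin{equation}\label{nu}
\nu=20\,(4q_0+3q_1\varrho+2q_2\varrho^2),\qquad\tfrac18\nu\varrho=q_1+2q_2\varrho+4q_4\varrho^3 .
\end{equation}
Eliminating $\nu$ gives
\begin{equation}\label{cubic}
(4q_4-5q_2)\varrho^3-\tfrac{15}2q_1\varrho^2+(2q_2-10q_0)\varrho+q_1=0 .
\end{equation}
This cubic has no rational root. Indeed, if $\ord_{17}\varrho\le0$, the first term has strictly smaller valuation than the others, and if $\ord_{17}\varrho\ge1$ the last term does. Let $\varrho$ be a real root. It is simple, so the Jacobian of \eqref{nu} with respect to $(\nu,\varrho)$ is invertible. Moreover $1,\varrho,\varrho^2$ are linearly independent over $\mathbb Q$. Since $q_1\neq0$, the first equation in \eqref{nu} gives
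\begin{equation}\label{irr}
\nu\notin\mathbb Q+\mathbb Q\varrho^2 .
\end{equation}

By the gaps in Lemma \ref{res}, $D\fB(z)$ is the direct sum of this $2\times2$ block and of one scalar for each resonant $l>3$. The monomial $x_1x_3x_l^2$ does not occur in $\cQ$. Hence that scalar is a nonzero multiple of $\nu-c-c'\varrho^2$ with $c,c'\in\mathbb Q$, and it is not zero by \eqref{irr}.

Finally, the mixed terms in \eqref{mu2} have zero time average, and $[P_{2j}]=\beta_j^2$ is rational. So $\mu_2\in\mathbb Q+\mathbb Q\varrho^2$, and $\tau\ne0$ by \eqref{irr}.
\end{proof}

\begin{remark}
As a check on \eqref{H4}--\eqref{IQ}, one can compute $q_0$ at fixed volume, that is, without the block $(l,k)=(0,0)$. The relative frequency shift $5q_0$ of the mode $P_2$ alone comes out as $-34409/58800$, in agreement with \cite{TB}.
\end{remark}

\begin{proof}[Proof of Proposition \ref{bif} for admissible $n$]
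Now $V=\R\varphi_1$ and $\cQ=qx_1^4$. The map $\fB$ is affine in $\nu$ with nonzero slope, and it vanishes at $\nu=8n(2n+1)q$. It remains to prove that $\tau\ne0$. We write $\ord=\ord_2$, and $\mathsf s(j)$ for the sum of the binary digits of $j$. Recall that
\[
\ord\beta_j=\mathsf s(j)-2j=-j-\ord(j!).
\]
By \eqref{product}, $\ord c_{nn}^k\ge-\log_2(4n)$. By \eqref{form}--\eqref{IQ}, $q$ is a sum of terms $(c_{nn}^k)^2$ times rational numbers with denominators at most $n^C$, where $C$ is an absolute constant. Hence
\begin{equation}\label{ordnu}
\ord\big(\nu/2\lambda_0\big)\ge-C'\log n .
\end{equation}
We shall show that $\ord\mu_2\le3\mathsf s(n)-4n$. Together with \eqref{ordnu}, this gives $\tau\ne0$ for large $n$.

Computing $\overline{\zeta_2}$ from \eqref{H3} and inserting it in \eqref{mu2}, we get
\begin{gather*}
\mu_2=-\tfrac32\sum_{j=0}^nc_{nn}^{2j}\beta_j^2W_j+\tfrac{15}{16}\beta_{n/2}^4,\\
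W_j:=\frac{n^2+n-1-\frac{d_n}{4n}\big(n-j(2j+1)\big)}{2(2j-1)(j+1)}+\frac{n(n+1)-j(2j+1)}4 .
\end{gather*}
For $j=n-i$, the number $c_{nn}^{2j}\beta_j^2$ equals $t_i:=\beta_i\beta_{n-i}^4/\beta_{2n-i}$ times a $2$-adic unit, and the unit is $1$ for $i=0$. We have $\ord t_0=3\mathsf s(n)-4n$. Since $n$ and $d_n$ are even,
\[
2W_n=\frac{n^2+n-1+nd_n/2}{(2n-1)(n+1)}-\frac{n^2}2
\]
is a unit. It is congruent to $1$ modulo $8$ if $8$ divides $n$.

Let $1\le i\le n$ and $o_i:=\ord\big(n!/(n-i)!\big)\ge\ord n\geq1$. We have $\ord(i!)\le i-1$ and $\ord\big((2n)!/(2n-i)!\big)\le i+o_i$. Therefore
\[
\ord(t_i/t_0)=2i-\ord(i!)+4o_i-\ord\frac{(2n)!}{(2n-i)!}\ge1+3o_i .
\]
Also $\ord W_{n-i}\ge-2-\ord n-\ord(n-i+1)\ge-2-2o_i$. So the quotient of the term $j=n-i$ by the term $j=n$ has valuation at least $o_i$, and
\begin{equation}\label{twoterms}
\mu_2=-\tfrac34\,t_0\,(2W_n)(1+\xi)+\tfrac{15}{16}\beta_{n/2}^4,\qquad\ord\xi\ge\ord n .
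\end{equation}
The two terms have valuations $3\mathsf s(n)-4n-2$ and $4\mathsf s(n)-4n-4$. If $\mathsf s(n)\ne2$ these are different, and the claim follows.

If $\mathsf s(n)=2$, then $n=2^a+2^b$ with $b\ge3$ and $a\ge b+3$, by admissibility. Odd squares are $1$ modulo $8$, so the odd part of $t_0$ is congruent modulo $8$ to the odd part of $(4n)!$. The latter is $\prod_{i\ge0}p(\lfloor4n/2^i\rfloor)$, where $p(m)$ is the product of the odd numbers up to $m$. Modulo $8$ the function $p$ has period $8$, with $p(0)=p(1)=p(2)=1$ and $p(4)=3$. The residues of $\lfloor4n/2^i\rfloor$ lie in $\{0,1,2,4\}$, and $4$ occurs exactly twice, so the product is $1$ modulo $8$. Then \eqref{twoterms} gives $2^{4n-4}\mu_2\equiv-3+15\equiv4\pmod8$, that is, $\ord\mu_2=6-4n$.
\end{proof}

\section{Solution of the Full Equation}\label{secnm}
We fix $n$ and $z$ as in Proposition \ref{bif}. Since $D\fB(z)$ is invertible, the equation $\fB+O(\e)=0$ can be solved order by order. This gives a formal solution $w=\e z+O(\e^2)$ of $F(\e,w)=0$. Let $w_\e$ be its truncation at an order $N\geq2$, to be chosen later. We look for $v\in\cX$ such that
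\begin{equation}\label{eqv}
\tilde F(\e,v):=F(\e,w_\e+v)=0,
\end{equation}
and we put $\fL(\e,v):=D_v\tilde F(\e,v)$. Functions of $(\lambda,u)$ are regarded as functions of $(\e,v)$ through \eqref{defF}. We work on an interval $\e\in[\eta/2,\eta]$. Constants may depend on $n$ and $N$, but not on $\eta$. Losses of derivatives, denoted by $d$, never depend on $N$.

\subsection{Fundamental Properties}
We use smooth tame maps in the sense of Hamilton \cite[Part II]{Ham}. These are smooth maps which, together with each of their derivatives, locally satisfy estimates $\|f(u)\|_s\lesssim_s1+\|u\|_{s+d}$ for all $s$, with a fixed $d$. They are closed under composition. They include nonlinear differential operators, and the composition and inversion of diffeomorphisms of compact manifolds. If a smooth tame family of linear maps has a tame family of inverses, the latter is smooth tame.

For zonal functions, the norms $\|\cdot\|_s$ and the $C^s$ norms in $(t,\theta)$ control each other with a fixed loss. Indeed $\|P_k(\cos\theta)\|_{C^s}\lesssim K_k^s$, and $\cos k\theta$ is a bounded polynomial of degree $k$ in $\cos\theta$. We use either scale.

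\begin{lemma}[Regularity of $\cF$]\label{reg}
The map $\cF$ is smooth tame near $(\lambda_0,0)$.
\end{lemma}
\begin{proof}
Only $G(\zeta)\chi$ needs a comment. Map the unit ball $\mathbb B$ onto $\Omega_t$ by a diffeomorphism which is smooth tame in $u$ and is the identity for $u=0$. Let $\Delta_u$ be the pull-back of the Laplacian. On $\T\times\mathbb B$, for $r\in\N$, let $\|\cdot\|_{s,r}$ be the sum of the $H^s$ norms of the space derivatives of order at most $r$. If $\Delta_u\Phi=f$ and $\Phi=0$ on the boundary, then
\begin{equation}\label{elliptic}
\|\Phi\|_{s,r+2}\lesssim_{s,r}\|f\|_{s,r}+\|u\|_{s+d}\|f\|_{0,r}
\end{equation}
for $\|u\|_d$ small, with $d=d(r)$. This is the usual estimate for the Dirichlet problem at fixed $t$, applied to the time derivatives of the equation, with the commutators bounded by interpolation. The lemma follows from the rules recalled above.
\end{proof}

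Let $S_L$ be the projector on the modes with $|l|+K_k\le L$. It satisfies the smoothing estimates
\begin{equation}\label{smooth}
\|S_Lf\|_{s+a}\le L^a\|f\|_s,\qquad\|(1-S_L)f\|_s\le L^{-a}\|f\|_{s+a},\qquad a\in\N.
\end{equation}
The third property is proved in Section \ref{seclin}.

\begin{proposition}[Invertibility of the linearized operator]\label{inv}
There exist $d$ and finitely many smooth tame complex valued functions $m_j^\pm(\lambda,u)$, $j\ge2$, independent of $N$ and invariant under $u\mapsto u(\cdot+\pi)$, such that the following holds. Set
\[
\sigma:=\frac{\sqrt\lambda}{\mu(u)},\qquad\delta^\pm_{l,k}:=\sigma l\pm K_k^{3/2}+\sum_{j\ge2}m_j^\pm K_k^{(3-j)/2}.
\]
Let $k_0\ge1$, and let $\eta$ be small depending on $N$ and $k_0$. Suppose that $\e\in[\eta/2,\eta]$, $v\in\cX$, $\|v\|_d\le\eta^6$, and
\begin{equation}\label{mel}
|\delta^\pm_{l,k}(\e,v)|\ge\eta^3k^{-2}\qquad\text{for all }l\in\Z\text{ and all even }k\ge k_0 .
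\end{equation}
Then $\fL(\e,v):\cX\to\cX$ is bijective, and for all $s\in\N$
\begin{equation}\label{invest}
\|\fL(\e,v)^{-1}f\|_s\lesssim_s\eta^{-10}\big(\|f\|_{s+d}+\|v\|_{s+d}\|f\|_d\big).
\end{equation}
\end{proposition}

\subsection{Nash-Moser Scheme}
For a function $v(\e)$ defined on a subset of $[\eta/2,\eta]$, let $\lip v_s$ be the sum of its supremum and its Lipschitz constant in the norm $\|\cdot\|_s$. After enlarging $d$, we may assume that $d\ge21$ and that the following estimates hold whenever $\lip v_{2d}\le\eta^6$:
\begin{gather}
\lip{\tilde F(v)}_s\lesssim_s\eta^N+\lip v_{s+d},\qquad\lip{\fL(v)h}_d\lesssim\lip h_{2d},\label{lip1}\\
\lip{\tilde F(v+h)-\tilde F(v)-\fL(v)h}_d\lesssim\lip h_{2d}^2\qquad\text{if }\lip h_{2d}\le\eta^6,\label{lip2}\\
\lip{\fL(v)^{-1}f}_s\lesssim_s\eta^{-20}\big(\lip f_{s+d}+\lip v_{s+d}\lip f_d\big)\qquad\text{on the set where \eqref{mel} holds}.\label{lip3}
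\end{gather}
The first two lines follow from Lemma \ref{reg}, since $\tilde F(\e,0)$ vanishes to order $N+1$ at $\e=0$. The third follows by applying \eqref{invest} twice in the identity $\fL^{-1}-\fL'^{-1}=\fL^{-1}(\fL'-\fL)\fL'^{-1}$, where $\fL,\fL'$ correspond to two values of $\e$. We now fix $N:=14d+1$.

\begin{lemma}[Measure of the resonant sets]\label{meas}
There is $k_0$ such that, for $\eta$ small, $\lip v_d\le\eta^6$ and $k\ge k_0$,
\[
\big|\big\{\e:\ |\delta^\pm_{l,k}(\e,v(\e))|<2\eta^3k^{-2}\text{ for some }l\text{ and some sign}\big\}\big|\lesssim\eta^2k^{-2}.
\]
\end{lemma}
\begin{proof}
Along $v=0$ we have $\sigma=\omega_n(1+\tau\e^2+O(\e^3))$, by \eqref{u12}--\eqref{twist}. Here we used that the component in $V$ of the second order term of $u$ has zero time average, so it does not affect $\mu_2$. Moreover $u_1(\cdot+\pi)=-u_1$, so the derivative of $m_j^\pm(\e,0)$ vanishes at $\e=0$. Inserting $v(\e)$ changes $\sigma$ and $m_j^\pm$ by functions with Lipschitz constant $O(\eta^6)$. Since $\tau\ne0$, we obtain
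\[
|\sigma(\e)-\sigma(\e')|\ge c\eta|\e-\e'|,\qquad|m_j^\pm(\e)-m_j^\pm(\e')|\le C\eta|\e-\e'| .
\]
For large $k$, the inequality $|\delta_{l,k}^\pm|<1$ forces $|l|\simeq k^{3/2}$. For these $l$ and for $k\ge k_0$,
\[
|\delta_{l,k}^\pm(\e)-\delta_{l,k}^\pm(\e')|\ge\eta\,(c|l|-C'k^{1/2})|\e-\e'|\gtrsim\eta k^{3/2}|\e-\e'| .
\]
So each of these $O(k^{3/2})$ values of $l$ excludes a set of diameter $O(\eta^2k^{-7/2})$.
\end{proof}

We fix this $k_0$. Let $L_i:=\eta^{-(3/2)^i}$, $v_0:=0$ and $\mathcal G_0:=[\eta/2,\eta]$. Define recursively
\begin{gather*}
\mathcal G_{i+1}:=\big\{\e\in\mathcal G_i:\ |\delta^\pm_{l,k}(\e,v_i(\e))|\ge(1+2^{-i})\eta^3k^{-2}\ \text{for all }l\text{ and all }k\ge k_0\big\},\\
v_{i+1}:=v_i-S_{L_i}g_i,\qquad g_i:=\fL(v_i)^{-1}\tilde F(v_i)\qquad\text{on }\mathcal G_{i+1}.
\end{gather*}

\begin{proposition}\label{nm}
For $\eta$ small the sequence is well defined. For every $\e\in\mathcal G_\infty:=\bigcap_i\mathcal G_i$, it converges in all the norms $\|\cdot\|_s$ to a solution $v\in\cX$ of \eqref{eqv} with $\|v\|_{2d}\le\eta^6$. The set $\mathcal G_\infty$ is closed and $|\mathcal G_0\setminus\mathcal G_\infty|\lesssim\eta^2$.
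\end{proposition}
\begin{proof}
Let $a_i:=\lip{\tilde F(v_i)}_d$ and $b_i(s):=1+\lip{v_i}_{s+2d}$. We prove by induction that
\begin{equation}\label{ind}
a_i\le L_i^{-14d},\qquad b_i(31d)\le L_i^{6d},\qquad\lip{v_i-v_{i-1}}_{2d}\le L_{i-1}^{-11d}\quad(i\geq1).
\end{equation}
The case $i=0$ follows from \eqref{lip1} and the choice of $N$. If \eqref{ind} holds up to $i$, then $\lip{v_i}_{2d}\le\eta^6$. By \eqref{lip1} and \eqref{lip3},
\[
\lip{g_i}_0\lesssim\eta^{-20}a_i,\qquad\lip{g_i}_s\lesssim_s\eta^{-20}b_i(s).
\]
Moreover $\tilde F(v_{i+1})$ is the sum of $\fL(v_i)(1-S_{L_i})g_i$ and of the remainder in \eqref{lip2}. For $s\le31d$ and $\eta$ small, each factor $C_s\eta^{-20}$ is at most $L_i^d$. Hence \eqref{smooth} gives
\begin{gather*}
\lip{v_{i+1}-v_i}_{2d}\le L_i^{3d}a_i,\qquad b_{i+1}(s)\le L_i^{3d}b_i(s),\\
a_{i+1}\le L_i^{-28d}b_i(31d)+L_i^{6d}a_i^2\le2L_i^{-22d}.
\end{gather*}
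Since $L_{i+1}=L_i^{3/2}$, this proves \eqref{ind} for $i+1$.

For an arbitrary $s$, the inequality for $b_{i+1}(s)$ holds for all large $i$, so $b_i(s)\le C(s,\eta)L_i^{6d}$. Interpolating between $\|\cdot\|_0$ and $\|\cdot\|_{2s}$, we get $\|v_{i+1}-v_i\|_s^2\le C'(s,\eta)L_i^{-11d+9d}$. Thus $v_i$ converges in every norm, and the limit solves \eqref{eqv}.

The sets $\mathcal G_i$ are closed, by continuity. Let $i\ge1$, $\e\in\mathcal G_i$ and $k_0\le k\le L_i$. For $|l|\lesssim k^{3/2}$, replacing $v_{i-1}$ by $v_i$ changes $\delta^\pm_{l,k}$ by at most $CL_i^{3/2}L_{i-1}^{-11d}\le2^{-i}\eta^3L_i^{-2}$. For the other $l$ we have $|\delta_{l,k}^\pm|\ge1$. So only the degrees $k>L_i$ can remove a point from $\mathcal G_i$. By Lemma \ref{meas},
\[
|\mathcal G_0\setminus\mathcal G_\infty|\lesssim\eta^2\Big(1+\sum_{i\ge1}L_i^{-1}\Big)\lesssim\eta^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
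The first assertion is in Lemma \ref{res}. We may assume that $d\ge s$. Let $\mathcal C$ be the union of the sets $\mathcal G_\infty$ for $\eta=2^{-j}\e_0$, $j\in\N$. It satisfies \eqref{density}. For $\e\in\mathcal C$, Proposition \ref{nm} gives a smooth solution of \eqref{eqF} with $\lambda=\lambda_0+O(\e^2)$ and $\|u-\e u_1\|_{2d}\lesssim\e^2$. The coefficient of $P_n\cos t$ in $\zeta$ is $\e+O(\e^2)\ne0$, so the minimal period in the rescaled time is $2\pi$.
\end{proof}

\section{Invertibility of the Linearized Operator}\label{seclin}
In this section we prove Proposition \ref{inv}. In Sections \ref{seccalc} and \ref{secred}, operators depend on $(\lambda,u)$ near $(\lambda_0,0)$, and they act on complex zonal functions with no parity in $t$.

\subsection{From the sphere to the circle}\label{seccalc}
\begin{definition}
A family of operators $A$ is \emph{tame of order $m$} if for every $r\in\R$ there is $d$ such that, for $|\lambda-\lambda_0|+\|u\|_d\le1/d$,
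\begin{equation}\label{tame}
\|Af\|_{s,r}\lesssim_{s,r}\|f\|_{s,r+m}+\|u\|_{s+d}\|f\|_{0,r+m}\qquad\text{for all }s\in\N .
\end{equation}
\end{definition}
Orders add under composition. Only finitely many values of $r$ will be used in the end, so a single $d$ will serve for all of them. Suppose that the matrix of $A$ in the basis $e^{ilt}e_k$ satisfies
\begin{equation}\label{matrix}
|A_{l,k}^{l',k'}|\le c(l-l',k-k')K_{k'}^m,\qquad\sum_{q\in\Z^2}(1+|q|)^sc(q)\lesssim_s1+\|u\|_{s+d}\quad\text{for all }s.
\end{equation}
Then $A$ is tame of order $m$, by the inequalities of Peetre and Young.

For a smooth function $a(t,y)=\sum_{p\in2\Z}\hat a_p(t)e^{ipy}$, let $T_a$ be the Toeplitz operator
\[
T_ae_k:=\sum_{p\ge-k}\hat a_p(t)e_{k+p}.
\]
\begin{definition}
An operator $A=A(t)$, acting at each fixed time, belongs to $\Psi^m$ if there are symbols $a_j(t,y)$, smooth tame in $(\lambda,u)$, such that $A-\sum_{0\le j<2M}T_{a_j}K^{m-j/2}$ is tame of order $m-M$ for every $M\in\N$. We call $a_0$ the principal symbol.
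\end{definition}
The symbols are determined by the asymptotics of the matrix entries of $A$ as $k\to\infty$. In particular, the principal symbol of a Hermitian operator is real, and its mean in $y$ is the limit of the diagonal entries divided by $K_k^m$.

\begin{lemma}[Calculus]\label{calc}
Let $A\in\Psi^m$ and $B\in\Psi^{m'}$ have principal symbols $a$ and $b$. Then $AB\in\Psi^{m+m'}$, with principal symbol $ab$. Moreover $[A,B]\in\Psi^{m+m'-1}$, with principal symbol $-i(m\,a\,b_y-m'\,b\,a_y)$.
\end{lemma}
\begin{proof}
The $(k,k')$ entry of $T_{ab}-T_aT_b$ is $\sum_{k''<0}\hat a_{k-k''}\hat b_{k''-k'}$. In this sum $|k''-k'|>K_{k'}$, so \eqref{matrix} holds with any negative order. Taylor's formula for $(K_{k'}+p)^m$ shows that
\[
K^mT_b-\sum_{j<M}\binom mjT_{(-i\partial_y)^jb}\,K^{m-j}
\]
satisfies \eqref{matrix} with order $m-M$. The lemma follows from these two facts.
\end{proof}

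\begin{lemma}[Multiplications and vector fields]\label{mult}
Let $f(t,\theta)$ be zonal, let $X(t,\theta)$ be odd and $\pi$-periodic in $\theta$, and let both be smooth tame in $(\lambda,u)$. Then the multiplication by $f$ is in $\Psi^0$, and $X\partial_\theta\in\Psi^1$.
\end{lemma}
\begin{proof}
The entry $\langle P_je_ke_{k+p}\rangle$ is bounded by $1$ and vanishes for $|p|>j$. For $|p|\le j\le k$, by \eqref{product}, it equals
\[
\beta_{\frac{j+p}2}\beta_{\frac{j-p}2}\,\frac{\sqrt{K_k(K_k+p)}}{g+\frac12}\prod_{i=0}^{j-1}\frac{g-i}{g-i-\frac12},\qquad g=K_k+\frac{j+p-1}2 .
\]
This is a holomorphic function of $1/K_k$ in the disc of radius $1/(4j+4)$, where it is bounded by an absolute constant. By Cauchy's estimates,
\[
\langle P_je_ke_{k+p}\rangle=\sum_{i<M}\alpha_i(j,p)K_k^{-i}+O_M\big(K_j^MK_k^{-M}\big),\qquad|\alpha_i(j,p)|\lesssim_iK_j^i,
\]
for $K_k\ge8j+8$. For smaller $k$ the same formula is trivially true. We sum it against the coefficients of $f$ in the basis $e^{ilt}P_j$. The resulting symbols are tame linear functions of $f$, and the remainder satisfies \eqref{matrix} with order $-M$.

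For the vector field, $f:=\int_0^\theta X$ is zonal and $2X\partial_\theta=[f,K^2]-(\Delta f)$. We conclude by Lemma \ref{calc}.
\end{proof}

Let $\vartheta(t,\theta):=\ell(t)^{-1}\int_0^\theta\sqrt{R^2+R_\theta^2}$ be the normalized arclength of the meridian. The function $\vartheta-\theta$ is odd and $\pi$-periodic in $\theta$. So $\theta\mapsto\vartheta$ is a diffeomorphism of $\Sp$, smooth tame in $u$, which preserves the zonal functions.

\begin{lemma}[Dirichlet-Neumann operator]\label{dn}
In the coordinate $\vartheta$, the operator $\mathcal N:\Phi|_{\Sigma_t}\mapsto\partial_{\mathbf n}\Phi$ belongs to $\ell^{-1}K+\Psi^0$.
\end{lemma}
\begin{proof}
Near $\Sigma_t$ we use normal coordinates $(\rho,\vartheta)$, where $\ell\rho$ is the distance from $\Sigma_t$. Using a cutoff, we extend them to a diffeomorphism with the unit ball as in Lemma \ref{reg}, with $1-\rho$ as the radius. On zonal functions, near $\rho=0$,
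\[
\ell^2\Delta_u=\partial_\rho^2+b\,\partial_\rho+a\,\Delta+c\sin2\vartheta\,\partial_\vartheta,\qquad a|_{\rho=0}=1,
\]
where $a,b,c$ are smooth tame zonal functions depending on $(t,\rho)$.

Let $\mathcal E^m$ be the set of finite sums $\sum_{j\ge0}\rho^jA_je^{-\rho K}$ with $A_j\in\Psi^{m+j}$. Multiplication by $\rho$ lowers $m$ by one, and $\partial_\rho$ raises it by one. Replace $a,b,c$ by Taylor polynomials in $\rho$ of high degree. By Lemmas \ref{calc} and \ref{mult}, $\ell^2\Delta_u-(\partial_\rho^2-K^2)$ then maps $\mathcal E^m$ to $\mathcal E^{m+1}$. If $A\in\Psi^{m+j}$, then $\rho^{j+1}AK^{-1}e^{-\rho K}\in\mathcal E^{m-2}$, and modulo $\mathcal E^{m-1}$
\[
(\partial_\rho^2-K^2)\big(\rho^{j+1}AK^{-1}e^{-\rho K}\big)\equiv-2(j+1)\rho^jAe^{-\rho K}+j(j+1)\rho^{j-1}AK^{-1}e^{-\rho K}.
\]
By descending induction on $j$, any error in $\mathcal E^m$ can therefore be reduced to $\mathcal E^{m-1}$ by a corrector in $\mathcal E^{m-2}$ which vanishes at $\rho=0$.

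We start from $e^{-\rho K}$, whose error is in $\mathcal E^1$. For any $M$, we obtain
\[
E=e^{-\rho K}+\sum_{j\ge1}\rho^jA_je^{-\rho K},\qquad A_j\in\Psi^{j-1},
\]
with error in $\mathcal E^{-M}$. Multiply $E\psi$ by a fixed cutoff in $\rho$, equal to $1$ near $0$, and apply the exact operator $\Delta_u$. The result $f$ is a finite sum of terms $g\,\rho^jAe^{-\rho K}\psi$, with $g(t,\rho,\vartheta)$ smooth tame and $A\in\Psi^{j-M}$. This includes the Taylor remainders and the derivatives of the cutoff, which are divisible by a high power of $\rho$. Since $(\rho K)^je^{-\rho K}$ is bounded,
\[
\|f\|_{s,r}\lesssim\|\psi\|_{s,r-M}+\|u\|_{s+d}\|\psi\|_{0,r-M},\qquad r\in\N .
\]
By \eqref{elliptic} and the trace theorem, $\mathcal N\psi-\ell^{-1}(K-A_1)\psi$ satisfies the same bound. Increasing $M$ changes $A_1$ by terms of lower and lower order. Given a real $r$ and a number of terms in the expansion, we obtain \eqref{tame} for the remainder by taking $M$ large enough.
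\end{proof}

\begin{lemma}[Flows]\label{flow}
Let $S$ be a finite sum of operators $T_aK^m$ and $K^mT_a$, with smooth tame symbols and $m\le\frac12$, whose terms of positive order form a Hermitian operator. Then $e^{i\xi S}$ is tame of order $0$, uniformly for $|\xi|\le1$. For $A\in\Psi^{m'}$ we have $e^{-iS}Ae^{iS}\in\Psi^{m'}$, with the asymptotic expansion
\[
A+i[A,S]-\tfrac12[[A,S],S]+\dots,
\]
and $e^{-iS}\partial_te^{iS}=\partial_t+i\int_0^1e^{-i\xi S}S_te^{i\xi S}d\xi$. The same holds for $2\times2$ matrices if $S$ has negative order.
\end{lemma}
\begin{proof}
Let $\mathsf w(l,k):=(|l|+K_k)^sK_k^r$ and $q=(l-l',k-k')$. The mean value theorem and Peetre's inequality give
\[
|\mathsf w(l,k)-\mathsf w(l',k')|K_{k'}^{1/2}\lesssim(1+|q|)^{|r|+2}\big(\mathsf w(l',k')+(1+|q|)^sK_{k'}^r\big).
\]
This bounds the commutator of $S$ with the weight $\mathsf w$. The Hermitian part of $S$ drops out of the energy identity, so a solution of $\partial_\xi f=iSf$ satisfies
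\[
\big|\partial_\xi\|f\|_{s,r}\big|\lesssim\|f\|_{s,r}+\|u\|_{s+d}\|f\|_{0,r}.
\]
Galerkin approximation and Gronwall's lemma, used first with $s=0$, give the flow and its estimate. The expansion is Taylor's formula in $\xi$ for $e^{-i\xi S}Ae^{i\xi S}$. Each commutator with $S$ lowers the order by at least $\frac12$, so the integral remainder is tame of order as negative as we wish. The last identity is Duhamel's formula.
\end{proof}

\subsection{Reduction to a diagonal operator $D$}\label{secred}
Let $\cL:=D_u\cF(\lambda,u)$.
\begin{proposition}\label{red}
For every $M\in\N$ we can write
\[
\cL=C_1\Theta\,(D+\mathcal R)\,\Theta^{-1}C_2 .
\]
Here $D$ is diagonal, with entries $i\delta^+_{l,k}$ and $i\delta^-_{l,k}$ of the form described in Proposition \ref{inv}, and $\mathcal R$ is tame of order $-M$. The operators $\Theta^{\pm1}$ are tame of order $\frac14$. The operators $C_1^{\pm1},C_2^{\pm1}$ satisfy \eqref{tame} with $m=0$ for all $r\in\N$.
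\end{proposition}
\begin{proof}
Below, $\partial_t^{-1}f$ and $\partial_y^{-1}f$ denote the zero-mean primitive of $f$ minus its mean.

\emph{Step 1: the good unknown} (compare \cite{Lan,BJL}). We return to $\psi=\omega\chi$, with $\omega=\sqrt\lambda$. The radial and angular velocities on the surface are
\[
B=\frac{G\psi+\nabla R\cdot\nabla\psi}{R^2+|\nabla R|^2},\qquad Z=\frac{\nabla\psi-B\nabla R}{R^2}.
\]
Under a variation $(\hat\zeta,\hat\psi)$ the radius varies by $\hat\zeta/R^2$, so the variation of $\Phi$ has boundary value $U=\hat\psi-B\hat\zeta/R^2$. The divergence theorem in the layer between the two surfaces gives
\begin{equation}\label{shape}
\delta(G\psi)=GU-\dv(\hat\zeta Z).
\end{equation}
Next, $\mathcal T'(\zeta,\psi)$ equals $R^{-2}\big(\frac12|\nabla\psi-B\nabla R|^2+\frac12R^2B^2-B\,G\psi\big)$, and this expression is stationary with respect to $B$. Hence
\[
\delta\mathcal T'=Z\cdot\nabla U-BR^{-2}\delta(G\psi)+a\hat\zeta
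\]
for a smooth tame function $a$. We subtract $B/R^2$ times the linearization of $\omega\zeta_t-G\psi$ from that of $\omega\psi_t+\mathcal T'+H$. Up to invertible matrices of smooth tame functions on both sides, $\cL$ becomes
\[
\omega\partial_t+\begin{pmatrix}\dv(Z\,\cdot\,)&-G\\ P&Z\cdot\nabla\end{pmatrix},
\]
acting on $(\hat\zeta,U)$. The operator $P$ is the Hessian of $\mathcal U$ plus a multiplication, so it is symmetric. The normal displacement of the surface is $\hat\zeta/\mathfrak m$, so the second order part of $P$ is that of $-\mathfrak m^{-1}\Delta_{\Sigma_t}$.

\emph{Step 2: the highest order.} We conjugate with the change of variable $\theta\mapsto\vartheta$, made unitary on $L^2(\Sp)$ by the square root of its Jacobian. The diagonal entries remain real first order differential operators with a common principal part. The off-diagonal entries remain symmetric. By Lemmas \ref{calc}--\ref{dn},
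\[
G\in\frac{\mathfrak m}{\ell}K+\Psi^0,\qquad P\in\frac1{\mathfrak m\ell^2}K^2+\Psi^1 .
\]
We conjugate with $\operatorname{diag}(\alpha,\alpha^{-1})$, where $\alpha^4=\mathfrak m^2\ell$. This preserves the symmetry and makes both leading coefficients equal to $\ell(t)^{-3/2}$. We divide by this function and take $t+\mu^{-1}\partial_t^{-1}(\ell^{-3/2})$ as the new time, so that $\omega\partial_t$ becomes $\sigma\partial_t$.

The operations so far define $C_1$ and $C_2$. They consist of multiplications and of a diffeomorphism of $\T\times\Sp$ which maps time slices to time slices. Their estimates follow from the chain rule and interpolation.

Now we conjugate with $\operatorname{diag}(K^{-1/4},K^{1/4})$. The result is
\[
\sigma\partial_t+\begin{pmatrix}W&-\hat G\\ \hat P&W\end{pmatrix}\quad\text{modulo }\Psi^0,
\]
where $\hat G,\hat P\in K^{3/2}+\Psi^{1/2}$ are real and symmetric, and $W\in\Psi^1$ is real and antisymmetric. The diagonal entries of $W$ in the basis $e_k$ vanish, so its principal symbol has zero mean in $y$. Passing from the two components $(f_1,f_2)$ to $f_1\pm if_2$, we get
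\begin{equation}\label{complex}
\sigma\partial_t+\begin{pmatrix}iA_+&B_+\\ B_-&iA_-\end{pmatrix},\qquad B_\pm\in\Psi^{1/2}.
\end{equation}
Modulo $\Psi^0$, the operator $A_\pm\mp K^{3/2}$ is a Hermitian element of $\Psi^1$ whose principal symbol has zero mean in $y$.

\emph{Step 3: decoupling.} Suppose that $B_\pm\in\Psi^m$, $m\le\frac12$, with principal symbols $b_\pm$. We conjugate \eqref{complex} with $e^{iS}$, where $S$ is off-diagonal with entries $\pm\frac12T_{b_\pm}K^{m-3/2}$. The commutator with $\operatorname{diag}(iK^{3/2},-iK^{3/2})$ cancels $T_{b_\pm}K^m$. All the other new terms have order at most $m-\frac12\le0$. So the form of $A_\pm$ is preserved, and after finitely many steps $B_\pm\in\Psi^{-M}$. From now on these entries belong to the remainder, whose order is not changed by the flows of Lemma \ref{flow}.

\emph{Step 4: the dependence on $y$.} We treat each scalar operator $\sigma\partial_t+iA_\pm$ separately. Suppose that the symbols of $A_\pm$ of order greater than $m$ do not depend on $y$, where $m\le1$, and let $a$ be the symbol of order $m$. Put
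\[
b:=\mp\tfrac23\partial_y^{-1}a,\qquad S:=\tfrac12\big(T_bK^{m-1/2}+K^{m-1/2}T_b\big).
\]
Lemma \ref{flow} applies: for $m=1$ the symbol $a$ is real and $S$ is Hermitian, and for $m\le\frac12$ the order of $S$ is at most $0$. By Lemma \ref{calc}, $i[\pm K^{3/2},S]$ has order $m$ and principal symbol $\pm\frac32b_y$. So the conjugation with $e^{iS}$ replaces $a$ by its mean in $y$. The other commutators and the term containing $S_t$ have order at most $m-\frac12$.

For $m=1$ the mean is zero. This first conjugation is unitary at each time, so the new $A_\pm$ is still Hermitian modulo $\Psi^0$, and its symbol of order $\frac12$ is real. After finitely many steps,
\[
A_\pm=\pm K^{3/2}+\sum_{j=2}^{2M+2}\tilde m_j^\pm(t)K^{(3-j)/2}\quad\text{modulo }\Psi^{-M},\qquad\tilde m_2^\pm\text{ real}.
\]

\emph{Step 5: the dependence on $t$.} We conjugate with $e^{iS}$, where
\[
S:=-\sigma^{-1}\sum_j\big(\partial_t^{-1}\tilde m_j^\pm\big)K^{(3-j)/2}.
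\]
Lemma \ref{flow} applies because $\tilde m_2^\pm$ is real. This replaces each $\tilde m_j^\pm$ by its time average $m_j^\pm$ and gives $D$.

The operator $\Theta$ is the product of $\operatorname{diag}(K^{-1/4},K^{1/4})$, a constant matrix, and the flows of Steps 3--5. The $m_j^\pm$ are averages of symbols, so they are smooth tame. Every step commutes with the translations of time, so the $m_j^\pm$ are invariant under $u\mapsto u(\cdot+\pi)$.
\end{proof}

\subsection{Invertibility of $\fL$}\label{secinv}
We assume the hypotheses of Proposition \ref{inv}, and let $d$ increase finitely many times. Note that $\|u\|_s\lesssim_s\eta+\|v\|_s$. By \eqref{defF}, the operator $\fL=\fL(\e,v)$ is a rank one perturbation of $\cL$:
\begin{equation}\label{rank}
\fL h=\cL h+h^0\mathsf z,\qquad\mathsf z:=\e\,\partial_\lambda\cF-\cL\varphi_1,\qquad\|\mathsf z\|_s\lesssim_s1+\|v\|_{s+d}.
\end{equation}
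We construct three operators $Q_1,Q_2,Q_3$ on $\cX$, and we write $\fL Q_j=1-E_j$.

\begin{lemma}[Small error]\label{Q1}
There exist $p\in\N$, independent of $N$, and an operator $Q_1$ such that
\[
\|Q_1f\|_s\lesssim_s\eta^{-2}\|f\|_{s+p},\qquad\|E_1f\|_s\lesssim_s\eta^4\|f\|_{s+p}+\eta^{-2}\|v\|_{s+p}\|f\|_p .
\]
\end{lemma}
\begin{proof}
In this proof $O(\e^j)$ denotes an operator bounded by $C_s\e^j$ from $\|\cdot\|_{s+p}$ to $\|\cdot\|_s$, for all $s$ and some $p$. Let $\fL_\e:=\fL(\e,0)=\cL_0+Y$, so that $Y=O(\e)$. Differentiating the Lyapunov-Schmidt reduction of Section \ref{secbif} with respect to $\Pi w=\e z$ gives
\[
\Pi Y\Pi-\Pi Y\cL_0^{-1}Y\Pi=\e^2D\fB(z)\Pi+O(\e^3).
\]
Put $\Gamma:=\cL_0^{-1}(1-Y\cL_0^{-1})$. Since $\cL_0\cL_0^{-1}=1-\Pi$, we have
\[
1-\fL_\e\Gamma=\Pi(1-Y\cL_0^{-1})+(Y\cL_0^{-1})^2=\Pi+O(\e).
\]
Consequently
\[
\fL_\e(1-\Gamma Y)\Pi=(1-\fL_\e\Gamma)Y\Pi=\e^2D\fB(z)\Pi+O(\e^3).
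\]
By Proposition \ref{bif} we can define
\[
Q_0:=\Gamma+\e^{-2}(1-\Gamma Y)D\fB(z)^{-1}\Pi=O(\e^{-2}),
\]
and $E_0:=1-\fL_\e Q_0=O(\e)$. Let $Q_1:=Q_0(1+E_0+E_0^2+E_0^3)$. Then $E_1=E_0^4-(\fL-\fL_\e)Q_1$. The estimate follows from Lemma \ref{reg} and $\|v\|_d\le\eta^6$.
\end{proof}

We apply Proposition \ref{red} with $M:=3(p+4)$. This fixes the functions $m_j^\pm$ of Proposition \ref{inv}.

The operator $\cL$ is real, and it commutes with the involution $(\zeta,\chi)(t)\mapsto(\zeta,-\chi)(-t)$. So it commutes with the real-linear projector $\mathsf P$ onto $\cX$, which is bounded in all our norms. If $\tilde Q$ is any operator and $Q=\mathsf P\tilde Q$, then \eqref{rank} gives, for $f\in\cX$,
\begin{equation}\label{proj}
(1-\fL Q)f=\mathsf P(1-\cL\tilde Q)f-(Qf)^0\,\mathsf z .
\end{equation}

\begin{lemma}[Error smoothing in space]\label{Q2}
There is $Q_2$ such that
\[
\|Q_2f\|_s+\|E_2f\|_{s,M}\lesssim_s\eta^{-3}\big(\|f\|_{s+3}+\|v\|_{s+d}\|f\|_3\big).
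\]
\end{lemma}
\begin{proof}
Let $\pi_0$ be the projector on the degrees $k<k_0$. It is tame of every order. By \eqref{mel}, $D^{-1}(1-\pi_0)$ is diagonal, with entries at most $\eta^{-3}k^2$. Take
\[
\tilde Q:=C_2^{-1}\Theta D^{-1}(1-\pi_0)\Theta^{-1}C_1^{-1},\qquad Q_2:=\mathsf P\tilde Q .
\]
Then
\[
1-\cL\tilde Q=C_1\Theta\big(\pi_0-\mathcal RD^{-1}(1-\pi_0)\big)\Theta^{-1}C_1^{-1}.
\]
The estimates follow from Proposition \ref{red} and \eqref{proj}.
\end{proof}

\begin{lemma}[Error smoothing in time]\label{Q3}
There is $Q_3$ such that $\|Q_3f\|_s\lesssim\|f\|_s$ and, for integers $0\le r\le M$,
\[
\|E_3f\|_{s+1,r}\lesssim_s\|f\|_{s,r+3}+\|v\|_{s+d}\|f\|_{0,r+3}.
\]
\end{lemma}
\begin{proof}
By \eqref{eqF}, $\cL=\lambda J\partial_t+A$ with $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. By Step 1 of Proposition \ref{red} and Lemmas \ref{mult} and \ref{dn}, $A$ satisfies \eqref{tame} with $m=2$ for $r\in\N$. Take $\tilde Q:=(\lambda J)^{-1}(1+\partial_t)^{-1}$ and $Q_3:=\mathsf P\tilde Q$. Then
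\[
1-\cL\tilde Q=(\lambda J-A)\tilde Q,\qquad\|\tilde Qf\|_{s+1,r+2}\lesssim\|f\|_{s,r+3},
\]
and we conclude by \eqref{proj}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inv}]
Let
\[
Q:=Q_2+Q_3\sum_{j=0}^{p+3}E_3^jE_2+Q_1E_3^{p+4}E_2,\qquad E:=E_1E_3^{p+4}E_2 .
\]
The sum telescopes, and $\fL Q=1-E$. By Lemmas \ref{Q1}--\ref{Q3}, $Q$ satisfies an estimate of the form \eqref{invest} with $\eta^{-5}$ in place of $\eta^{-10}$. Since $M=3(p+4)$, Lemmas \ref{Q2} and \ref{Q3} give
\[
\|E_3^{p+4}E_2f\|_{s+p+1}\lesssim_s\eta^{-3}\big(\|f\|_s+\|v\|_{s+d}\|f\|_3\big),\qquad s\ge3 .
\]
By Lemma \ref{Q1} it follows that
\begin{equation}\label{E}
\|Ef\|_{s+1}\lesssim_s\eta\|f\|_s+\eta^{-5}\|v\|_{s+d}\|f\|_3,\qquad s\ge3 .
\end{equation}
We may assume that $\|v\|_{d+3}\le\eta^6$. Then \eqref{E} gives $\|Ef\|_3\le\frac12\|f\|_3$ for $\eta$ small. So the equation $g=f+Eg$ has a solution with $\|g\|_3\le2\|f\|_3$, in the completion of $\cX$ for this norm. Since $E$ gains one derivative, induction on $s$ shows, with no further condition on $\eta$, that $g\in\cX$ and
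\[
\|g\|_s\lesssim_s\|f\|_s+\eta^{-5}\|v\|_{s+d}\|f\|_3,\qquad s\geq3 .
\]
Thus $h:=Qg$ solves $\fL h=f$ and satisfies \eqref{invest}.

It remains to see that $\fL$ is injective. Since $\fL$ is onto, \eqref{rank} shows that the range of $\cL$ in $\cX$ has codimension at most $1$. The operator $\cL$ is the Hessian of \eqref{action}, so it is symmetric, and its kernel meets its range only in $0$. Hence $\dim\ker\cL-\operatorname{codim}\operatorname{Rg}\cL\le0$. This algebraic index is not changed by a perturbation of finite rank. Therefore $\ker\fL=\{0\}$.
\end{proof}

\end{document}
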